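\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{sublem}[equation]{Lemma}
\newtheorem{subcor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{cosa}[thm]{}
\newtheorem{subcosa}[equation]{}
\numberwithin{equation}{thm}

\newcommand{\D}{\mathsf D}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\CO}{\mathcal O}
\newcommand{\CE}{\mathcal E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\ct}{\mathbin{\lrcorner}}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
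\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Derived equivalence and Kuranishi spaces]{Derived equivalence, Hochschild cohomology and Kuranishi spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that smooth complex projective varieties with equivalent derived categories have isomorphic Kuranishi spaces. Thus rigidity, unobstructedness and the number $h^1(X,T_X)$ are derived invariants, in every dimension. Moreover, the Gerstenhaber algebras $\oplus\,\textup H^q(X,\wedge^pT_X)$ of two such varieties are related by an isomorphism that preserves the bidegree $(p,q)$ for $p+q\le2$. In particular, the two varieties have isomorphic schemes of Poisson structures. The main step transports vector and bivector fields, with coefficients in any power of the canonical bundle, across an arbitrary Fourier--Mukai equivalence. It is combined with a theorem of Abuaf on $\textup H^2(X,\CO_X)$ and a conjugacy criterion for one-parameter subgroups.
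\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The Hochschild theory of a smooth complex projective variety $X$ can be set up in two ways. One starts from the diagonal $\delta\colon X\to X\times X$ and the complex $\mathsf L\delta^*\mathsf R\delta_*\CO_X$, and uses only operations on derived categories; this is the approach of \cite{Cal} and of the bivariant theory of \cite{AJL}. The other uses differential forms and polyvector fields. The Hochschild--Kostant--Rosenberg (HKR) theorem identifies the resulting groups:
\[
\HH_k(X)\cong\bigoplus_{p-q=k}\textup H^q(X,\Omega_X^p),\qquad
\HH^k(X)\cong\bigoplus_{p+q=k}\textup H^q(X,\wedge^pT_X).
\]
The left sides depend only on the bounded derived category $\D(X)$ of coherent sheaves. The summands on the right carry most of the geometry, and an equivalence $\D(X)\simeq\D(Y)$ mixes them. So one asks which summands are nevertheless determined by $\D(X)$. For homology the expected answer is ``all of them''; this is Kontsevich's conjecture on Hodge numbers.

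For cohomology, the case of most direct geometric interest is
\[
\HH^2(X)\cong \textup H^2(X,\CO_X)\oplus\textup H^1(X,T_X)\oplus\textup H^0(X,\wedge^2T_X).
\]
This space classifies first-order deformations of the category of coherent sheaves. Its three parts correspond to twisting by a gerbe, to deforming $X$ itself, and to making $X$ noncommutative. Toda \cite{To2} extended derived equivalences along such deformations, and already for abelian varieties a deformation of one kind is matched with a deformation of another. Hence an equivalence does not, as it stands, compare the classical deformation theories of $X$ and $Y$. Our main result is that they agree all the same.

\begin{mainthm}\label{A}
Let $X$ and $Y$ be smooth complex projective varieties with $\D(X)\simeq\D(Y)$. Then the Kuranishi spaces $\Def(X)$ and $\Def(Y)$ are isomorphic as germs of complex spaces, nilpotents included.
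\end{mainthm}

So $h^1(X,T_X)=h^1(Y,T_Y)$, and $X$ is rigid, or unobstructed, exactly when $Y$ is. No hypothesis is made on the dimension, on the canonical bundle, or on the equivalence. There is a companion statement for the product and the Schouten bracket.

\begin{mainthm}\label{B}
For $X$ and $Y$ as above, there is an isomorphism of Gerstenhaber algebras
\[
\bigoplus_{p,q}\textup H^q(X,\wedge^pT_X)\cong\bigoplus_{p,q}\textup H^q(Y,\wedge^pT_Y)
\]
taking $\textup H^q(X,\wedge^pT_X)$ onto $\textup H^q(Y,\wedge^pT_Y)$ whenever $p+q\le2$.
\end{mainthm}

On the way we obtain numerical invariants involving the canonical bundle~$\omega$.

\begin{mainthm}\label{C}
For every $m\in\ZZ$, the following numbers are derived invariants of a smooth complex projective variety $X$\textup:
\[
h^0(X,T_X\otimes\omega_X^m),\qquad h^0(X,\wedge^2T_X\otimes\omega_X^m),\qquad h^1(X,\omega_X^m).
\]
\end{mainthm}

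In degree one, the invariance of $h^1(X,\CO_X)$ and $h^0(X,T_X)$ is due to Popa and Schnell \cite{PS}, who build on work of Rouquier \cite{Ro}. In degree two, the invariance of $h^2(X,\CO_X)$ was recently proved by Abuaf \cite{Ab}. His theorem, recalled in~\ref{abuaf}, is an essential ingredient here. So is his device of composing the equivalence with powers of an ample line bundle and extracting one block of the induced map. For hyperk\"ahler varieties, and more generally for direct factors of holomorphic symplectic varieties, all the HKR summands are accounted for by the results of Taelman \cite{Ta} and Abuaf \cite{Ab}.

These last results come from the action of Hochschild cohomology on $\textup H^*(X,\CC)$. That action does not detect bivector fields in general: on a rational surface, for instance, they all act by zero. To get around this, we show that an equivalence is generically a family of equivalences between varieties with numerically trivial canonical bundle, and that a polyvector field can be tested on the members of the family. The fibration used is a variant of those obtained by Kawamata \cite{Ka} and Toda \cite{To1} from pluricanonical systems; see also \cite{CLP}. It is supplied by the quotient theorem of Campana and Koll\'ar, and so needs no pluricanonical sections.

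Section~\ref{review} states the known results that will be used. Section~\ref{setup} gives a criterion, in terms of algebraic groups alone, for two gradings to be conjugate. The fibration is constructed in section~\ref{fibering}. The hypothesis of the criterion is checked in section~\ref{checking}, where Theorem~\ref{C} is proved. In section~\ref{realization} the criterion is applied to two automorphism groups, giving Theorems~\ref{B} and~\ref{A}. The point for Theorem~\ref{A} is that, by Kontsevich's formality theorem, $\Def(X)$ and $\Def(Y)$ are the fixed loci of two $\Gm$-actions on a single formal scheme. We prove that these actions are conjugate to every finite order. Section~\ref{examples} contains examples and consequences.

The isomorphisms in Theorems~\ref{A} and~\ref{B} are not canonical, and it is not asserted that corresponding fibers of the two Kuranishi families are derived equivalent. The general question for HKR summands of degree three or more, like Kontsevich's conjecture, is left open.

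\section{Review of Hochschild cohomology and Fourier--Mukai transforms}\label{review}

\begin{cosa}
A \emph{variety} is a connected smooth projective $\CC$-scheme. Functors between derived categories are understood to be derived, and $\CO_x$ is the skyscraper sheaf at a closed point $x$. An \emph{equivalence} $\Phi\colon\D(X)\to\D(Y)$ is exact and $\CC$-linear. By Orlov's theorem it has a kernel $P\in\D(X\times Y)$. Then $X$ and $Y$ have the same dimension, the kernel of $\Phi^{-1}$ has the same support as $P$, and
\begin{equation}\label{serre}
P\otimes\pr_X^*\omega_X\cong P\otimes\pr_Y^*\omega_Y.
\end{equation}
For all this, see \cite[Chapters 4--6]{Hu}. A line bundle $L$ will also stand for the autoequivalence $L\otimes-$. ``For almost all $z$'' means ``for all but finitely many integers~$z$.''
\end{cosa}

\begin{cosa}\label{atiyah}
A perfect complex $E$ on a smooth $\CC$-scheme $X$ has an Atiyah class $\at_E\colon E\to E\otimes\Omega^1_X[1]$. We use the following properties \cite[\S3]{BF1}.

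(i) $\at_{E\otimes E'}=\at_E\otimes1+1\otimes\at_{E'}$.

(ii) For a map $i\colon F\to X$ of smooth schemes, $i^*\Omega^1_X\to\Omega^1_F$ takes $i^*\at_E$ to~$\at_{i^*E}$.

(iii) For a bounded complex of free modules, $\at_E$ is represented, up to sign, by the exterior derivative of the matrix of the differential.
\end{cosa}

\begin{cosa}\label{hkr}
For a line bundle $M$ on a variety $X$, set
\begin{gather*}
\HH^k(X,M)=\Ext^k_{X\times X}(\delta_*\CO_X,\delta_*M),\\
\HT^{p,q}(X,M)=\textup H^q(X,\wedge^pT_X\otimes M),\qquad \HT^k(X,M)=\bigoplus_{p+q=k}\HT^{p,q}(X,M).
\end{gather*}
We omit $M$ when it is $\CO_X$. Let $J_X\colon\HT^k(X,M)\to\HH^k(X,M)$ be the isomorphism given by contraction with the square root $\sum_jt_j(X)$ of the Todd class, followed by the HKR map. Through $J_X$, a class $\gamma\in\HT^k(X,M)$ defines a natural transformation
\[
\gamma_E\colon E\to E\otimes M[k]\qquad(E\in\D(X)).
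\]
The HKR map is contraction with the exponential of the universal Atiyah class \cite[\S4]{Cal}, \cite{BF2}. Hence for $\beta\in\HT^{k,0}(X,M)$,
\begin{equation}\label{action}
\beta_E=\beta\ct a_k(E),\qquad a_k(E)=\sum_{j=0}^kt_j(X)\,\frac{\at_E^{k-j}}{(k-j)!}.
\end{equation}
This formula defines $\beta_E$ on any smooth scheme, compatibly with \'etale pullback. Other conventions multiply the terms of $a_k$ by nonzero universal constants, and our arguments are unaffected by such changes.

\begin{subcosa}\label{points}
Let $\gamma\in\HT^k(X,M)$ have component $\gamma^{k,0}$ in $\HT^{k,0}(X,M)$. Then
\[
\gamma_{\CO_x}=0\ \text{ for all }x\in X\quad\Longleftrightarrow\quad\gamma^{k,0}=0.
\]
Indeed, $\gamma_{\CO_x}$ can be computed on an affine neighborhood of $x$. There the other components of $\gamma$ vanish, as do the $t_j$ with $j>0$. By \ref{atiyah}(iii) applied to a Koszul resolution, $\gamma_{\CO_x}\in\Ext^k(\CO_x,\CO_x\otimes M)$ is then, up to sign, the value of $\gamma^{k,0}$ at~$x$.
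\end{subcosa}
\end{cosa}

\begin{cosa}\label{transport}
By \eqref{serre}, an equivalence $\Psi\colon\D(X)\to\D(Y)$ induces isomorphisms $\HH^k(X,\omega_X^m)\cong\HH^k(Y,\omega_Y^m)$; see \cite{Or}, \cite[\S6.1]{Hu}. Using $J_X$ and $J_Y$ we view them as isomorphisms
\[
\Psi_*\colon\HT^k(X,\omega_X^m)\to\HT^k(Y,\omega_Y^m).
\]
They are given by conjugating kernels, so that
\begin{equation}\label{conj}
\gamma_E=0\quad\Longleftrightarrow\quad(\Psi_*\gamma)_{\Psi(E)}=0.
\end{equation}
For $m=0$ they are compatible with composition of equivalences. For a linear map $u$ between such spaces, $u^{p,q}$ will denote its \emph{diagonal block}: the restriction of $u$ to $\HT^{p,q}$, followed by projection to $\HT^{p,q}$.

\begin{subcosa}\label{formality}
Let $\ft_X$ be the Dolbeault complex of $\oplus_p\wedge^pT_X$ with the Schouten bracket. It is a differential graded Lie algebra with $\textup H^i(\ft_X)=\HT^{i+1}(X)$. We will use the following form of the formality theorem.

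\emph{The map $\Psi_*\colon\HT^*(X)\to\HT^*(Y)$ is an isomorphism of Gerstenhaber algebras, and it is induced by an $L_\infty$-quasi-isomorphism $\ft_X\to\ft_Y$.}

This combines three known results. First, $J_X$ is an isomorphism of Gerstenhaber algebras, induced by an $L_\infty$-quasi-isomorphism from $\ft_X$ to the derived global sections of the complex of polydifferential operators \cite{Kon}, \cite{CV}, \cite{LSX}. Second, the latter is a model for the Hochschild cochain complex of the differential graded category of perfect complexes \cite{Ye}, \cite{LV}. Third, that cochain complex, with its higher structure, is invariant under Fourier--Mukai equivalences~\cite{Ke}.
\end{subcosa}

\begin{subcosa}\label{cohomological}
Let $\Psi^H\colon\textup H^*(X,\CC)\to\textup H^*(Y,\CC)$ be the cohomological transform. It commutes with complex conjugation, preserves the grading by $p-q$, and preserves the Mukai pairing \cite[\S5.2]{Hu}. When $c_1=0$, that pairing is $\langle v,w\rangle=\int v^\vee\wedge w$, where $v^\vee=(\sqrt{-1})^jv$ for $v$ of degree $j$.

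A class $\gamma\in\HT^{p,q}(X)$ acts by contraction, $\iota_\gamma\colon\textup H^{r,s}(X)\to\textup H^{r-p,s+q}(X)$, and
\[
\Psi^H\circ\iota_\gamma=\iota_{\Psi_*\gamma}\circ\Psi^H\qquad(\gamma\in\HT^*(X)).
\]
This follows from \cite[Theorem 1.4]{CRV} and \cite[Theorem 1.2]{MS}; see \cite[\S2.1]{Ab}.
\end{subcosa}
\end{cosa}

\begin{thm}[Abuaf]\label{abuaf}
Let $\Phi\colon\D(X)\to\D(Y)$ be an equivalence, $L$ an ample line bundle on $Y$, and $0\le k\le2$. For almost all $z$, the block
\[
\big((L^z\Phi)_*\big)^{0,k}\colon\textup H^k(X,\CO_X)\to\textup H^k(Y,\CO_Y)
\]
is bijective.
\end{thm}

For $k=0$ this is trivial. For $k=1,2$, apply \cite[Theorem 1 and the proof of Proposition 2.1]{Ab} to $\Phi^{-1}$. It is shown there that the block is the value at $-z$ of a matrix of polynomials whose value at $\sqrt{-1}$ is invertible.

\section{The underlying setup}\label{setup}

This section concerns two gradings that come from one algebraic group. The group need not be reductive.

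\begin{cosa}\label{linked}
Fix a connected complex linear algebraic group $\Gamma$ and two homomorphisms $\lambda,\mu\colon\Gm\to\Gamma$. For a finite-dimensional algebraic representation $W$ of $\Gamma$, let $W^\lambda_e$ be the subspace where $\lambda(t)$ acts by $t^e$, and let $\pr^\lambda_e$ be the projection to it along the other weight spaces. Use similar notation for $\mu$.

Say that $\lambda$ and $\mu$ are \emph{linked at $(W,e)$} if the following two conditions hold.

(i) The weights of $\lambda$ and of $\mu$ in $W$ are all $\le e$, or they are all $\ge e$.

(ii) There are $g,g'\in\Gamma$ such that both of the maps
\[
\pr^\mu_e\circ\, g\colon W^\lambda_e\to W^\mu_e,\qquad \pr^\lambda_e\circ\, g'\colon W^\mu_e\to W^\lambda_e
\]
are injective.

These conditions persist when $\lambda$ and $\mu$ are replaced, independently, by conjugates.
\end{cosa}

\begin{prop}\label{criterion}
There exists $c\in\Gamma$ such that $\mu'=c\mu c^{-1}$ commutes with $\lambda$, and such that $W^{\mu'}_e=W^\lambda_e$ whenever $\lambda$ and $\mu$ are linked at $(W,e)$.
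\end{prop}

\begin{proof}
Choose a Levi subgroup $H\subset\Gamma$, a maximal torus $T\subset H$, and opposite Borel subgroups $B^\pm=TU^\pm$ of $H$. Then $T$ is a maximal torus of $\Gamma$. After conjugating $\lambda$ and $\mu$ separately, we may assume that both are dominant cocharacters of $T$. It suffices to show that then $W^\mu_e=W^\lambda_e$ for every linked pair $(W,e)$. We treat the case where all weights are $\le e$. For the other case, interchange $B^+$ and $B^-$.

Let $W'\subset W$ be a subrepresentation. It is stable under $g$, $g'$ and all weight projections. So the maps in \ref{linked}(ii) restrict to injections in both directions between $(W')^\lambda_e$ and $(W')^\mu_e$, and these restrictions are therefore bijective. Apply this to the terms of a composition series of $W$. It follows that \ref{linked}(ii) also holds for the direct sum $V$ of the composition factors.

The unipotent radical of $\Gamma$ acts trivially on $V$. Hence the set of $h\in H$ for which $\pr^\lambda_e\circ\, h$ is injective on $V^\mu_e$ is nonempty. Being open, it contains an element $ub$ of the big cell, with $u\in U^-$ and $b\in B^+$. Since $\mu$ is dominant and has no weight above $e$, we have $bV^\mu_e=V^\mu_e$. Since $\lambda$ is dominant, $u$ preserves $\ker\pr^\lambda_e=\oplus_{j<e}V^\lambda_j$. Consequently
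\[
V^\mu_e\cap\bigoplus_{j<e}V^\lambda_j=0.
\]
As $\lambda$ and $\mu$ commute, this means $V^\mu_e\subset V^\lambda_e$. The two spaces have the same dimension, so they are equal. Finally, $V\cong W$ as representations of $T$, and so $W^\mu_e=W^\lambda_e$.
\end{proof}

\section{Fibering an equivalence}\label{fibering}

\begin{cosa}\label{quotient}
We need the following quotient theorem \cite{Cam}, \cite[Theorem IV.4.16]{Kol}.

\emph{Let $X$ and $Y$ be varieties, and let $Z\subset X\times Y$ be a closed subset with connected fibers $Z_y\subset X$ $(y\in Y)$. Consider the smallest equivalence relation on $X$ under which any two points of the same $Z_y$ are equivalent. Then there are a dense open set $X^\circ\subset X$ and a proper surjective morphism $X^\circ\to B$, each fiber of which is a whole equivalence class.}
\end{cosa}

\begin{prop}\label{fibration}
Let $\Phi\colon\D(X)\to\D(Y)$ be an equivalence with kernel $P$. There exist dense open sets $X^\circ\subset X$ and $Y^\circ\subset Y$, a smooth affine scheme $B$, and smooth projective surjections $f\colon X^\circ\to B$ and $g\colon Y^\circ\to B$ with connected fibers, such that\textup:

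\textup{(i)} For $(x,y)$ in the support of $P$, one has $x\in X^\circ$ if and only if $y\in Y^\circ$.

\textup{(ii)} The restriction $P^\circ$ of $P$ to $X^\circ\times Y^\circ$ is the direct image of a perfect complex $Q$ on $X^\circ\times_BY^\circ$.

\textup{(iii)} For each closed point $b\in B$, the restriction of $Q$ to $X_b\times Y_b$ is the kernel of an equivalence $\Phi_b\colon\D(X_b)\to\D(Y_b)$.

\textup{(iv)} The canonical bundles of $X_b$ and $Y_b$ are numerically trivial.
\end{prop}

\begin{proof}
Let $Z$ be the support of $P$, with projections $p\colon Z\to X$ and $q\colon Z\to Y$. Their fibers are the supports of the objects $\Phi(\CO_x)$ and $\Phi^{-1}(\CO_y)$. These objects have endomorphism ring $\CC$, so the fibers are nonempty and connected. Let $f\colon X^\circ\to B$ be given by~\ref{quotient}. After shrinking $B$, we may assume that $B=\spec R$ is smooth and that $f$ is smooth. Equivalence classes are connected, so $\Gamma(X^\circ,\CO)=R$.

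Put $Y^\circ=Y\setminus q(p^{-1}(X\setminus X^\circ))$. As $X^\circ$ is a union of equivalence classes, $p^{-1}X^\circ=q^{-1}Y^\circ$. This is (i). Call this set $Z^\circ$. It is proper over both $X^\circ$ and $Y^\circ$. By (i), $P^\circ$ and the restriction of the kernel of $\Phi^{-1}$ are still mutually inverse under convolution. Hence $\Ext^*(P^\circ,P^\circ)$ is isomorphic to the self-extension algebra of the diagonal of $X^\circ$, and also to that of the diagonal of $Y^\circ$. In particular $\Ext^{<0}(P^\circ,P^\circ)=0$, and the two multiplication maps
\[
R=\Gamma(X^\circ,\CO)\longrightarrow\End(P^\circ)\longleftarrow\Gamma(Y^\circ,\CO)
\]
are isomorphisms. The resulting identification $R=\Gamma(Y^\circ,\CO)$ defines $g\colon Y^\circ\to B$. For $r\in R$, the function $r\otimes1-1\otimes r$ acts by zero on $P^\circ$, so $gq=fp$ on $Z^\circ$. Since $fp$ is proper and surjective and $q$ is surjective, $g$ is proper and surjective. Its fibers are connected, because $\Gamma(Y^\circ,\CO)=R$. Shrinking $B$ again, we may assume that $g$ is smooth.

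For (ii), represent $P^\circ$ by a bounded-below complex of injective modules over $\CO=\CO_{X^\circ\times Y^\circ}$. Its complex of global endomorphisms is a differential graded algebra over $R^e=R\otimes_\CC R$. Let $\CE$ be the subalgebra consisting of the terms of negative degree and the cycles of degree zero. By the preceding paragraph, $\CE\to\textup H^0(\CE)=R$ is a quasi-isomorphism of $R^e$-algebras, where $R^e\to R$ is multiplication. Since $\CO$ is flat over $R^e$, the map
\[
\CO\otimes_{R^e}\CE\longrightarrow\CO\otimes_{R^e}R=\CO_{X^\circ\times_BY^\circ}
\]
is a quasi-isomorphism of sheaves of differential graded algebras. So restriction of scalars along it is an equivalence of derived categories. As $P^\circ$ is a module over the source, it is isomorphic to the direct image of a complex $Q$ on $X^\circ\times_BY^\circ$. This $Q$ has bounded coherent cohomology on a smooth scheme, and so it is perfect.

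Let $\Phi^\circ$ be the functor with kernel $P^\circ$, and write $i$ for the inclusion of either $X_b$ or $Y_b$. Since $f$ and $g$ are flat, base change gives
\begin{equation}\label{basechange}
\Phi^\circ i_*\cong i_*\Phi_b,\qquad i^*\Phi^\circ\cong\Phi_b\,i^*.
\end{equation}
The same construction, with the same $f$ and $g$, applies to $\Phi^{-1}$ and yields functors $\Phi'_b$. By \eqref{basechange}, $i_*\Phi'_b\Phi_b(\CO_x)\cong\CO_x$ for $x\in X_b$, whence $\Phi'_b\Phi_b(\CO_x)\cong\CO_x$. Therefore $\Phi'_b\Phi_b$ is tensor product with a line bundle \cite[Corollary 5.23]{Hu}. The same holds for $\Phi_b\Phi'_b$, and (iii) follows.

For (iv) we use an observation of Kawamata \cite{Ka}. Let $C\to Z$ be a map from a smooth projective curve. Some cohomology sheaf of the pullback of $P$ to $C$ has positive rank. Taking its determinant in \eqref{serre} shows that $p^*\omega_X$ and $q^*\omega_Y$ have the same degree on $C$. Now let $S\subset X$ be closed. Every curve in $q(p^{-1}S)$ is the image of a curve in $p^{-1}S$. So if $\omega_X$ is numerically trivial on $S$, then $\omega_Y$ is numerically trivial on $q(p^{-1}S)$. The same holds with $X$ and $Y$ interchanged.

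Take $x\in X_b$, and define closed sets by $S_0=\{x\}$ and $S_{j+1}=pq^{-1}qp^{-1}S_j$. By induction, $\omega_X$ is numerically trivial on each $S_j$. The union of the $S_j$ is the equivalence class $X_b$, which is irreducible. As $\CC$ is uncountable, $X_b=S_j$ for some $j$. So $\omega_{X_b}\cong\omega_X|_{X_b}$ is numerically trivial. The same then follows for $Y_b=q(p^{-1}X_b)$.
\end{proof}

\section{Checking the linkage}\label{checking}

Theorem~\ref{abuaf} gives the injections required by \ref{linked}(ii) at one end of the HKR grading. In this section we establish them at the other end.

\begin{cosa}\label{invisible}
Let $\Psi\colon\D(X)\to\D(Y)$ be an equivalence. Call $\beta\in\HT^{k,0}(Y,\omega_Y^m)$ \emph{$\Psi$-invisible} if $\beta_{\Psi(\CO_x)}=0$ for every $x\in X$. By \eqref{conj} and \ref{points}, the $\Psi$-invisible elements form the kernel of the block
\[
(\Psi_*^{-1})^{k,0}\colon\textup H^0(Y,\wedge^kT_Y\otimes\omega_Y^m)\to\textup H^0(X,\wedge^kT_X\otimes\omega_X^m).
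\]
\end{cosa}

\begin{thm}\label{main}
Let $\Phi\colon\D(X)\to\D(Y)$ be an equivalence, $L$ an ample line bundle on $Y$, $0\le k\le2$, and $m\in\ZZ$. For almost all $z$, the only $L^z\Phi$-invisible element of $\HT^{k,0}(Y,\omega_Y^m)$ is zero.
\end{thm}

We prove this first when the canonical bundle is trivial, then when it is numerically trivial, and then in general.

\begin{sublem}\label{trivial}
Theorem~\textup{\ref{main}} holds if $\omega_X$ and $\omega_Y$ are trivial.
\end{sublem}

\begin{proof}
We may take $m=0$. Let $n=\dim X$, and let $\Psi=L^z\Phi$, where $z$ is such that $(\Psi_*)^{0,k}$ is bijective. By Theorem~\ref{abuaf} this excludes only finitely many $z$. Choose a nonzero $\sigma\in\textup H^{n,0}(X)$. Then $\tau=\Psi^H\sigma$ spans $\textup H^{n,0}(Y)$.

Let $\beta$ be $\Psi$-invisible, and put $\gamma=\Psi_*^{-1}\beta$, so that $\gamma^{k,0}=0$. Let $\alpha\in\textup H^k(X,\CO_X)$. The class $\overline{\iota_\alpha\sigma}$ has type $(k,n)$, so it pairs only with classes of type $(n-k,0)$. The component of $\iota_\gamma\sigma$ of that type is $\iota_{\gamma^{k,0}}\sigma=0$. By \ref{cohomological},
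\[
0=\langle\iota_\gamma\sigma,\,\overline{\iota_\alpha\sigma}\rangle
 =\langle\iota_\beta\tau,\,\overline{\iota_{\Psi_*\alpha}\tau}\rangle
 =\langle\iota_\beta\tau,\,\overline{\iota_{\alpha'}\tau}\rangle,
\qquad \alpha'=(\Psi_*)^{0,k}\alpha.
\]
The last equality holds because $\iota_\beta\tau$ has type $(n-k,0)$. As $\alpha$ varies, $\alpha'$ runs through $\textup H^k(Y,\CO_Y)$. Since $\tau$ trivializes $\omega_Y$, the class $\overline{\iota_{\alpha'}\tau}$ runs through $\textup H^{k,n}(Y)$. By Poincar\'e duality, the holomorphic form $\iota_\beta\tau$ is zero. As $\tau$ vanishes nowhere, $\beta=0$.
\end{proof}

\begin{sublem}\label{torsion}
Theorem~\textup{\ref{main}} holds if $\omega_X$ and $\omega_Y$ are numerically trivial.
\end{sublem}

\begin{proof}
The canonical bundles are then torsion \cite{Be}. Let $\pi_X\colon\tilde X\to X$ and $\pi_Y\colon\tilde Y\to Y$ be the canonical \'etale covers. By \cite{BM} (see also \cite[\S7.3]{Hu}), there is an equivalence $\tilde\Phi\colon\D(\tilde X)\to\D(\tilde Y)$ with $\pi_Y^*\Phi\cong\tilde\Phi\pi_X^*$. The bundle $\tilde L=\pi_Y^*L$ is ample, and
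\[
\pi_Y^*\big(L^z\Phi(\CO_x)\big)\cong\bigoplus_{\pi_X(\tilde x)=x}\tilde L^z\tilde\Phi(\CO_{\tilde x}).
\]
Formula \eqref{action} commutes with \'etale pullback. So if $\beta$ is $L^z\Phi$-invisible, then $\pi_Y^*\beta$ is $\tilde L^z\tilde\Phi$-invisible. Now apply Lemma~\ref{trivial}.
\end{proof}

A polyvector field need not be tangent to the fibers in Proposition~\ref{fibration}. The next lemma replaces it by one that is.

\begin{sublem}\label{descent}
Let $g\colon U\to B$ be a smooth projective map of smooth $\CC$-schemes, and $i\colon F\to U$ the inclusion of a connected closed fiber with numerically trivial canonical bundle. Let $M$ be a line bundle on $U$, let $k\le2$, and let $\beta\in\textup H^0(U,\wedge^kT_U\otimes M)$ satisfy $i^*\beta\ne0$. Then there are $j\le k$ and a nonzero $\beta'\in\textup H^0(F,\wedge^jT_F\otimes i^*M)$ such that, for every perfect complex $E$ on $U$,
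\[
\beta_{i_*i^*E}=0\quad\Longrightarrow\quad\beta'_{i^*E}=0.
\]
\end{sublem}

\begin{proof}
After shrinking $B$, we may assume that $F$ is cut out by the pullbacks $\phi_1,\dots,\phi_r$ of local coordinates on $B$. The $d\phi_l$ form a basis of the conormal bundle of $F$. For $I\subset\{1,\dots,r\}$, let $d\phi_I$ be the exterior product of the $d\phi_l$ with $l\in I$. Choose $I$ of maximal cardinality such that
\[
\beta':=d\phi_I\ct i^*\beta\ne0,
\]
and put $j=k-|I|$. By maximality, every $d\phi_l$ contracts $\beta'$ to zero. Hence $\beta'$ is a section of the subbundle $\wedge^jT_F\otimes i^*M$ of $i^*(\wedge^jT_U\otimes M)$.

Let $K$ be the Koszul complex of $\phi_1,\dots,\phi_r$, with generators $e_1,\dots,e_r$ in degree~$-1$. Then $i_*i^*E\cong E\otimes K$. The differential of $i^*K$ is zero, so
\[
i^*(E\otimes K)=\bigoplus_{I'\subset\{1,\dots,r\}}i^*E\otimes e_{I'}.
\]
By \ref{atiyah}(iii), $i^*\at_K=\pm\sum_ld\phi_l\otimes\partial/\partial e_l$. Thus the component of $i^*\at_K^s/s!$ from $e_I$ to $e_\varnothing$ is $\pm d\phi_I$ if $s=|I|$, and is zero otherwise. By \ref{atiyah}(i) and the binomial formula, the component of $i^*a_k(E\otimes K)$ from $i^*E\otimes e_I$ to $i^*E\otimes e_\varnothing$ is
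\[
\pm\,d\phi_I\wedge i^*a_j(E).
\]
So the corresponding component of $i^*(\beta_{E\otimes K})$ is $\pm\beta'\ct i^*a_j(E)$.

Because $\beta'$ is tangent to $F$, contraction with it factors through $i^*\Omega_U^j\to\Omega_F^j$. This map takes $i^*a_j(E)$ to $a_j(i^*E)$, by \ref{atiyah}(ii) and the triviality of the normal bundle of $F$. The component in question is therefore $\pm\beta'_{i^*E}$, and the lemma follows.

Let us check that the conventions in \eqref{action} do not matter. If $I=\varnothing$, the same universal expression $a_k$ is used on $U$ and on $F$. If $I\neq\varnothing$, then $j\le1$, and the only characteristic class that can occur in the component is $c_1(F)=0$. So the component is still a nonzero multiple of $\beta'\ct\at^j_{i^*E}$, and hence of $\beta'_{i^*E}$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{main}}]
Use the notation of Proposition~\ref{fibration}. The space $\HT^{k,0}(Y,\omega_Y^m)$ is finite-dimensional, and a section vanishing on $Y^\circ$ is zero. So there is a finite set $\Sigma\subset B$ such that no nonzero element of this space vanishes along all the $Y_b$ with $b\in\Sigma$. Put $\Psi=L^z\Phi$ and $\Psi_b=(L|_{Y_b})^z\Phi_b$. By Lemma~\ref{torsion}, for almost all $z$ the following holds: for every $b\in\Sigma$ and $j\le2$, no nonzero element of $\HT^{j,0}(Y_b,\omega^m_{Y_b})$ is $\Psi_b$-invisible. Fix such a $z$.

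Suppose that $\beta\ne0$ is $\Psi$-invisible. Choose $b\in\Sigma$ such that $\beta$ does not vanish along $Y_b$. Let $\beta'\ne0$ be given by Lemma~\ref{descent}. Since $\omega_Y|_{Y_b}\cong\omega_{Y_b}$, we have $\beta'\in\HT^{j,0}(Y_b,\omega^m_{Y_b})$. We obtain a contradiction by showing that $\beta'$ is $\Psi_b$-invisible.

Let $x\in X_b$. Take $\dim X_b$ general hyperplane sections of $X$ through $x$. By Bertini's theorem they meet $X_b$ in a reduced finite set $\{x_1,\dots,x_s\}$ containing $x$. Let $G$ be their Koszul complex on $X^\circ$, so that $i^*G\cong\oplus_l\CO_{x_l}$. Put $E=L^z\otimes\Phi^\circ(G)$. By \eqref{basechange},
\[
i^*E\cong\bigoplus_l\Psi_b(\CO_{x_l}),\qquad i_*i^*E\cong\bigoplus_l\Psi(\CO_{x_l})|_{Y^\circ}.
\]
As $\beta$ is $\Psi$-invisible, $\beta_{i_*i^*E}=0$. Hence $\beta'_{i^*E}=0$, and so $\beta'_{\Psi_b(\CO_x)}=0$, as required.
\end{proof}

\begin{cosa}\emph{Proof of Theorem~\textup{\ref{C}}.}
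By \ref{invisible} and Theorem~\ref{main}, for $k\le2$ there is an injection
\[
\textup H^0(Y,\wedge^kT_Y\otimes\omega_Y^m)\hookrightarrow\textup H^0(X,\wedge^kT_X\otimes\omega_X^m).
\]
By symmetry the dimensions are equal. Subtracting $h^0(T\otimes\omega^m)$ from the invariant $\dim\HT^1(X,\omega_X^m)$ gives $h^1(X,\omega_X^m)$.\qed
\end{cosa}

\section{Realization via automorphism groups}\label{realization}

\begin{cosa}\label{four}
Fix an equivalence $\Phi\colon\D(X)\to\D(Y)$ and ample line bundles $L_X$ and $L_Y$. Identify $\HT^*(X)$ with $\HT^*(Y)$ by means of $\Phi_*$. This space then has two bigradings, and two automorphisms $a=(L_X)_*$ and $b=(L_Y)_*$. Apply Theorems~\ref{abuaf} and~\ref{main} to $\Phi$ and to $\Phi^{-1}$. We find that for $k=1,2$ and almost all $z$, the following four maps are injective:
\begin{equation}\label{injections}
\begin{aligned}
\pr\circ\, b^z&\colon\HT^{0,k}(X)\to\HT^{0,k}(Y),&\qquad
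\pr\circ\, a^z&\colon\HT^{0,k}(Y)\to\HT^{0,k}(X),\\
\pr\circ\, a^{-z}&\colon\HT^{k,0}(X)\to\HT^{k,0}(Y),&
\pr\circ\, b^{-z}&\colon\HT^{k,0}(Y)\to\HT^{k,0}(X).
\end{aligned}
\end{equation}
In each case, $\pr$ is the projection for the bigrading to which the target belongs.
\end{cosa}

\begin{cosa}\emph{Proof of Theorem~\textup{\ref{B}}.}
By \ref{formality}, the identification in \ref{four} is one of Gerstenhaber algebras. Let $\Gamma$ be the identity component of the automorphism group of this finite-dimensional Gerstenhaber algebra. The index $q$ is additive for both the product and the bracket. So we get homomorphisms $\lambda,\mu\colon\Gm\to\Gamma$ by letting $\lambda(t)$ act by $t^q$ on $\HT^{p,q}(X)$, and $\mu(t)$ by $t^q$ on $\HT^{p,q}(Y)$.

The automorphism group has finitely many components, so $a^z$ and $b^z$ lie in $\Gamma$ for all sufficiently divisible $z$. By \eqref{injections}, $\lambda$ and $\mu$ are linked at $(\HT^k,0)$ and at $(\HT^k,k)$, for $k=1,2$. Let $c$ and $\mu'$ be as in Proposition~\ref{criterion}. Then $\lambda$ and $\mu'$ have the same weight spaces of weights $0$ and $k$ in $\HT^k$. As they commute, their weight-one spaces in $\HT^2$ agree too. Thus $c^{-1}\circ\Phi_*$ is an isomorphism of the required kind.\qed
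\end{cosa}

\begin{cosa}\label{hull}
We next recall how $\Def(X)$ sits inside the deformation space of $\ft_X$. For minimal $L_\infty$-models and their deformation spaces, see \cite[\S4]{Kon}.

Assign weight $p-1$ to forms with values in $\wedge^pT_X$. The differential of $\ft_X$ preserves weight, and weights add under the bracket. The weight-zero part is the Kodaira--Spencer algebra. Split $\ft_X$, weight by weight, into its cohomology and an acyclic complex. Homotopy transfer then gives a minimal $L_\infty$-structure $(\ell_r)_{r\ge2}$ on $\textup H^*(\ft_X)$, compatible with weights. Its weight-zero part is a minimal model of the Kodaira--Spencer algebra.

Let $\mathcal M_X$ be the formal subscheme of $\HT^2(X)$, completed at the origin, defined by the $\HT^3(X)$-valued equation
\[
\sum_{r\ge2}\frac1{r!}\,\ell_r(\xi,\dots,\xi)=0.
\]
It has the following properties.

(i) Its tangent space is $\HT^2(X)$, and $\Gm$ acts on $\mathcal M_X$, with weight $p-1$ on the summand $\HT^{p,2-p}(X)$.

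(ii) The fixed subscheme is the formal completion of $\Def(X)$. Indeed, it is obtained by setting the coordinates of nonzero weight equal to zero. What remains is the equation on $\textup H^1(X,T_X)$ given by the minimal model of the Kodaira--Spencer algebra, and this defines the formal Kuranishi space \cite{GM}.

(iii) For every equivalence $\Psi\colon\D(X)\to\D(Y)$, there is an isomorphism $\mathcal M_X\to\mathcal M_Y$ with tangent map $\Psi_*$. Indeed, by \ref{formality} there is an $L_\infty$-isomorphism of the minimal models with linear part $\Psi_*$.
\end{cosa}

\begin{cosa}\emph{Proof of Theorem~\textup{\ref{A}}.}
Use \ref{hull}(iii) to identify $\mathcal M_X$ and $\mathcal M_Y$, compatibly with the identification in \ref{four}. Let $(R,\fm)$ be their complete local ring, and $W=(\fm/\fm^2)^\vee=\HT^2$.

Fix $N\ge2$, and let $\Gamma$ be the identity component of the automorphism group of $\spec(R/\fm^N)$. This is a linear algebraic group, and the kernel of its action on $W$ is unipotent. The two actions in \ref{hull}(i) give homomorphisms $\lambda,\mu\colon\Gm\to\Gamma$, whose weights in $W$ lie in $\{-1,0,1\}$.

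By \ref{hull}(iii), the actions of $a$ and $b$ on $W$ lift to automorphisms of $\spec(R/\fm^N)$. Sufficiently divisible powers of the lifts lie in $\Gamma$. So by \eqref{injections}, $\lambda$ and $\mu$ are linked at $(W,1)$ and at $(W,-1)$. Proposition~\ref{criterion} gives a conjugate $\mu'$ of $\mu$ that commutes with $\lambda$ and has the same weight spaces of weights $\pm1$ in $W$. The weight-zero spaces then agree too. Hence $t\mapsto\lambda(t)\mu'(t)^{-1}$ is a homomorphism from $\Gm$ to a unipotent group, and so it is trivial. Thus $\lambda$ and $\mu$ are conjugate in $\Gamma$, and their fixed subschemes are isomorphic.

Let $A_N$ and $A'_N$ be the local rings of $\Def(X)$ and $\Def(Y)$ modulo the $N$-th powers of their maximal ideals. By \ref{hull}(ii), we have shown that $A_N\cong A'_N$ for all $N$.

It remains to pass to the limit. The set $I_N$ of $\CC$-algebra isomorphisms $A_N\to A'_N$ is a nonempty torsor under the algebraic group $\operatorname{Aut}(A_N)$. For $N'\ge N$, the image of $I_{N'}$ in $I_N$ is a coset of a closed subgroup. These images form a descending chain of nonempty closed subsets, which must stabilize. The stable images form an inverse system with surjective transition maps, so $\varprojlim I_N\neq\varnothing$. Hence the completed local rings of $\Def(X)$ and $\Def(Y)$ are isomorphic. By Artin's approximation theorem \cite{Ar}, formally isomorphic germs of complex spaces are isomorphic.\qed
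\end{cosa}

\section{Examples: abelian varieties, Poisson structures, threefolds}\label{examples}

\begin{cosa}
Let $Y$ be the dual of an abelian variety $X$ of dimension at least two, and let $\Phi$ be given by the Poincar\'e bundle. Then $\Phi_*$ takes $\textup H^2(X,\CO_X)$ onto $\textup H^0(Y,\wedge^2T_Y)$, and $\textup H^0(X,\wedge^2T_X)$ onto $\textup H^2(Y,\CO_Y)$; see \cite{To2}. So every bivector field on $Y$ is $\Phi$-invisible. This shows that the twist by $L^z$ in Theorem~\ref{main} cannot be omitted. It also shows that the isomorphism in Theorem~\ref{B} cannot in general be taken to be $\Phi_*$.
\end{cosa}

\begin{cosa}
The Poisson structures on $X$ form the closed subscheme of the vector space $\textup H^0(X,\wedge^2T_X)$ defined by $[\pi,\pi]=0$. The generic rank of a bivector field $\pi$ is twice the largest $r$ with $\pi^r\neq0$. Both notions are expressed in terms of the Gerstenhaber algebra and its subspace $\HT^{2,0}(X)$. So Theorem~\ref{B} gives:

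\begin{subcor}
If\/ $\D(X)\simeq\D(Y)$, there is a linear isomorphism
\[
\textup H^0(X,\wedge^2T_X)\cong\textup H^0(Y,\wedge^2T_Y)
\]
that preserves generic rank and identifies the two schemes of Poisson structures. In particular, the existence of a nonzero Poisson structure, or of a generically symplectic one, is a derived invariant.
\end{subcor}
\end{cosa}

\begin{cosa}
In dimension three, duality extends Theorem~\ref{C} to all degrees.

\begin{subcor}
For threefolds, all the numbers $h^q(X,\wedge^pT_X\otimes\omega_X^m)$ are derived invariants.
\end{subcor}

\begin{proof}
Write $h(p,q,m)$ for this number. Serre duality gives
\[
h(p,q,m)=h(3-p,3-q,2-m),\qquad\text{and also}\qquad h(3,q,m)=h(0,q,m-1).
\]
So it suffices to treat $p=0$ and $p=1$.

The numbers $h(0,0,m)$ and $h(0,1,m)$ are invariant, by \ref{transport} and Theorem~\ref{C}. Since $h(0,q,m)=h(0,3-q,1-m)$, this settles $p=0$.

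Theorem~\ref{C} gives the invariance of $h(1,0,m)$ and of $h(1,3,m)=h(2,0,2-m)$. It also gives that of
\[
h(1,1,m)=\dim\HT^2(X,\omega_X^m)-h(0,2,m)-h(2,0,m).
\]
To get $h(1,2,m)$, it remains to show that $\chi(X,T_X\otimes\omega_X^m)$ is invariant. By Riemann--Roch, this is a universal linear combination of the Chern numbers $c_1^3$, $c_1c_2$ and $c_3$. The first two are determined by the polynomial
\[
\chi(X,\omega_X^m)=(1-2m)\Big(\frac{m(m-1)}{12}\,c_1^3+\frac1{24}\,c_1c_2\Big),
\]
which is invariant by the case $p=0$. The third is $\sum_k(-1)^k\dim\HH_k(X)$.
\end{proof}
\end{cosa}

\end{document}
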